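\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Wcal{\mathcal W}
\def\Vcal{\mathcal V}
\def\Ccal{\mathcal C}
\def\Dcal{\mathcal D}
\def\hX{\widehat X}
\def\bX{\overline X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Cubulated groups with abelian cusps contain convex cocompact walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a finite-volume cusped hyperbolic manifold, of any dimension, has virtually compact special fundamental group. We prove that any two disjoint closed subsets of the sphere at infinity are separated by the limit set of a convex cocompact subgroup. The same holds in the Bowditch boundary of every virtually compact special group that is hyperbolic relative to virtually abelian subgroups.
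\end{abstract}

\maketitle

A group is {\em virtually compact special} if it has a subgroup of finite index that is the fundamental group of a compact special cube complex \cite{HW}. A group $K$ of isometries of a hyperbolic space {\em separates} two subsets $E$ and $F$ of the boundary if the complement of the limit set $\Lambda(K)$ is the disjoint union of two $K$-invariant open sets, one containing $E$ and the other containing $F$.

\begin{theorem}\label{manifolds}
Suppose $M={\mathbb H}^n/\Gamma$ is a finite-volume hyperbolic manifold with cusps and $\Gamma$ is virtually compact special. Then any two disjoint, non-empty, closed sets $E,F\subset\partial{\mathbb H}^n$ are separated by a convex cocompact subgroup $K\subset\Gamma$.

In particular ${\mathbb H}^n/K$ contains a closed, two-sided, possibly disconnected hypersurface whose pre-image in ${\mathbb H}^n$ separates $E$ from $F$. It is immersed in $M$, and no loop in it is parabolic.
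\end{theorem}

In dimension $3$, closed essential surfaces were found by Cooper, Long and Reid \cite{CLR}. Accidental parabolics were eliminated by Masters and Zhang \cite{MZ1}, \cite{MZ2}, and again by Baker and Cooper \cite{BC2}. Cooper and Futer \cite{CF} and Kahn and Wright \cite{KW} showed that there are enough closed quasi-Fuchsian surfaces to separate any two disjoint round discs. Theorem (\ref{manifolds}) extends this separation property to every dimension. Its hypothesis holds when $n=3$ \cite{Wise} and when $M$ is arithmetic \cite{BHW}, \cite{Wise}. For $n\ge5$ a cusped arithmetic manifold has no closed totally geodesic hypersurface, because an indefinite rational quadratic form in at least five variables is isotropic.

The proof uses neither a manifold nor totally geodesic hypersurfaces. Call a subgroup of a relatively hyperbolic group {\em convex cocompact} if it has a quasi-convex orbit in the cusped space. Equivalently, it is relatively quasi-convex and contains no infinite parabolic subgroup \cite{Hr}.

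\begin{theorem}\label{main}
Suppose $G$ is virtually compact special and hyperbolic relative to finitely many infinite, virtually abelian subgroups. Then any two disjoint, non-empty, closed subsets of the Bowditch boundary $\partial G$ are separated by a torsion-free convex cocompact subgroup of $G$.
\end{theorem}

It follows that $G$ has a word-hyperbolic subgroup without parabolics whose cohomological dimension is at least $\dim\partial G$, see (\ref{dimension}). If $\partial G$ is connected and the cusps have rank at least $2$, then $G$ acts relatively geometrically on a cube complex with finite edge stabilizers, see (\ref{relative}).

These results fall short of a full analogue of the $3$-dimensional theory in two ways. Virtual specialness is assumed, and it is not known for all hyperbolic manifolds. Also, for $n\ge4$ we do not show that $\Lambda(K)$ can be taken to be a sphere.

To prove (\ref{main}) we cut the cube complex along a periodic family of hyperplanes and study one complementary {\em chamber}. The family must cut every cusp into bounded pieces, so that the chamber carries no parabolics. It must also be so sparse that the faces of the chamber do not link up across the whole space. The {\em sparse wall theorem} (\ref{sparse}) meets both demands by choosing hyperplanes at random in a congruence covering. We have no control over the pattern in which the chosen hyperplanes meet, only over how many come near one point. The {\em chain combination theorem} (\ref{chain}) shows that this is enough. The group $K$ is the stabilizer of a {\em cluster} of faces.

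Section (\ref{genus}) shows that closed surfaces without accidental elements need not exist once cusps are replaced by boundary of higher genus. Section (\ref{compare}) compares the method with earlier ones.

\section{Cube complexes with cusps}

In this section we attach cusps to a cube complex, show that convex subcomplexes extend to uniformly quasi-convex sets, and prove the combination theorem.

Passing to a subgroup of finite index does not change the Bowditch boundary. So until the end of the proof of (\ref{main}) we assume that $G$ is the fundamental group of a compact cube complex which maps by a local isometry to the Salvetti complex of a right-angled Artin group \cite{HW}. Such Artin groups are bi-orderable \cite{DT}, so $G$ is torsion-free and has unique roots. If powers of two elements commute, then the elements commute. Thus the peripheral subgroups are free abelian.

The universal cover is a CAT(0) cube complex $X$. Unless stated otherwise, $X$ means its set of vertices with the edge-path metric $d_X$. The {\em carrier} $N(W)$ of a hyperplane $W$ is the set of endpoints of the edges dual to $W$. Carriers and half-spaces are convex, and a vertex outside a convex set is separated from it by a hyperplane. A hyperplane {\em crosses} a set if it separates two of its vertices.

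Each non-empty convex set $A\subset X$ has a nearest-point projection $\pi_A:X\to A$, with the following standard properties.
\begin{enumerate}
\item[(G1)] For each $a\in A$, the vertex $\pi_A(v)$ lies on a geodesic from $v$ to $a$. Hence if a convex set $Z$ meets $A$, then $\pi_A(Z)\subset A\cap Z$.
\item[(G2)] A hyperplane that separates $v$ from $\pi_A(v)$ does not cross $A$.
\item[(G3)] A hyperplane separates $\pi_A(v)$ from $\pi_A(v')$ iff it separates $v$ from $v'$ and crosses $A$. Hence $\pi_A$ does not increase distance.
\end{enumerate}

We use two published facts about a peripheral subgroup $P$. By Sageev and Wise \cite{SW}, every finite subset of $X$ lies in a convex set on which $P$ acts with finitely many orbits. If $Z_0$ is such a set, there is $B_0$ such that a geodesic in $X$ meets the $B_0$-neighborhood of $Z_0$ whenever the projections of its endpoints to $Z_0$ are at least $B_0$ apart. This is the contraction property of peripheral sets in an asymptotically tree-graded space \cite{DS}, \cite{Si}.

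\begin{lemma}\label{flats}
Each peripheral subgroup $P$ acts with finitely many orbits on a convex set $Z\subset X$ with the following property. There is $B\ge1$ such that $\pi_A(Z)$ has diameter at most $B$ for every convex set $A$ disjoint from $Z$.
\end{lemma}

\begin{proof}
Take $Z_0$ and $B_0$ as above, and let $Z$ be a $P$-cocompact convex set containing the $B_0$-neighborhood of $Z_0$. Then $Z$ lies in the $r$-neighborhood of $Z_0$ for some $r\ge1$. Set $B=B_0+2r$.

Suppose $z,z'\in Z$ have projections $a,a'\in A$ more than $B$ apart. The hyperplanes separating $a$ from $a'$ separate $z$ from $z'$, so all but at most $2r$ of them cross $Z_0$. By (G3) the projections of $a$ and $a'$ to $Z_0$ are more than $B_0$ apart. A geodesic from $a$ to $a'$ therefore meets $Z$, and it lies in $A$.
\end{proof}

Fix such a set for each of the finitely many peripheral subgroups, with a common $B$. Their translates, indexed by the peripheral cosets, are called {\em flats}. The conjugate of a peripheral subgroup that belongs to the flat $Z$ is denoted $P_Z$. There are finitely many $G$-orbits of pairs $(v,Z)$ with $v\in Z$, and of pairs $(W,Z)$ with $W$ a hyperplane crossing $Z$.

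The {\em cusped space} $\hX$ is the graph obtained from the $1$-skeleton of $X$ by attaching a {\em horoball} to each flat $Z$. The horoball has vertices $(v,k)$ with $v\in Z$ and $k\ge0$, where $(v,0)=v$. A vertical edge joins $(v,k)$ to $(v,k+1)$. For $k\ge1$ a horizontal edge joins $(v,k)$ to $(v',k)$ when $0<d_X(v,v')\le2^k$. We call $v$ the {\em foot} and $k$ the {\em height} of $(v,k)$.

The graph $\hX$ is locally finite and equivariantly quasi-isometric to the cusped space of Groves and Manning \cite{GM}. So its triangles are $\delta$-slim for some $\delta$, and its boundary is $\partial G$. Its metric is denoted $d$. We write $\bX=\hX\cup\partial G$, and $\Lambda(S)$ for the set of points of $\partial G$ in the closure of $S\subset\hX$. An edge at height $k$ moves the foot by at most $2^k$, so
\begin{equation}\label{feet}
\text{if $v\in X$ and $d(v,x)\le t$, then the foot of $x$ is within $d_X$-distance $t2^t$ of $v$.}
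\end{equation}
For $A\subset X$ let $\widehat A$ be the set of vertices of $\hX$ with foot in $A$.

\begin{lemma}\label{extend}
There is $\kappa$ such that $\widehat A$ is $\kappa$-quasi-convex in $\hX$ for every convex $A\subset X$. If the intersections of $A$ with flats have bounded diameter, then $A$ is also quasi-convex in $\hX$.
\end{lemma}

\begin{proof}
Extend $\pi_A$ over the horoball on $Z$ by sending $(v,k)$ to $(\pi_A(v),k)$ if $Z$ meets $A$, and to $\pi_A(v)$ otherwise. By (G1) this is a retraction onto $\widehat A$. By (G3) and (\ref{flats}), the images of adjacent vertices are joined by a path of length at most $B$ in the subgraph spanned by $\widehat A$. Thus geodesics of this subgraph are $B$-bilipschitz in $\hX$, and stability of quasi-geodesics gives $\kappa$. Under the extra hypothesis the foot map $\widehat A\to A$ is Lipschitz, so the same argument applies to $A$.
\end{proof}

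In the next result the constant does not depend on the number of pieces.

\begin{theorem}[chain combination theorem]\label{chain}
Given $\kappa,\sigma\ge0$ and an integer $m\ge1$, set
$$L=\kappa+\sigma+(4m+2)\delta+1.$$
Suppose $A_1,\dots,A_k$ are subsets of a geodesic space with $\delta$-slim triangles, and
\begin{enumerate}
\item[(C1)] each $A_i$ is $\kappa$-quasi-convex;
\item[(C2)] for $i<k$ some point of $A_i$ is within distance $\sigma$ of some point of $A_{i+1}$;
\item[(C3)] each closed ball of radius $2L$ meets $A_i$ for at most $m$ values of $i$.
\end{enumerate}
Then every geodesic from $A_1$ to $A_k$ lies in the $L$-neighborhood of $\bigcup A_i$.
\end{theorem}

\begin{proof}
We use induction on $k$. Let $z$ be a point on such a geodesic $\gamma$. Let $I$ consist of the index $1$ and the indices $i$ for which $A_i$ meets the closed $2L$-ball about $z$. Divide $\{1,\dots,k\}$ into {\em blocks}: the single elements of $I$, and the maximal intervals disjoint from $I$. There are at most $2m+2$ blocks.

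Join the endpoints of $\gamma$ by a path which has, for each block, one geodesic segment from the first set of the block to the last, and which has a segment of length at most $\sigma$ between consecutive blocks. It has at most $4m+3$ segments, so $z$ is within $(4m+2)\delta$ of one of them.

Suppose this segment belongs to an interval disjoint from $I$. The interval has fewer than $k$ terms, so by induction $z$ is within $L+(4m+2)\delta<2L$ of one of its sets. This contradicts the definition of $I$. Any other segment lies within $\max(\kappa,\sigma)$ of some $A_i$, so $z$ is within $L$ of $\bigcup A_i$.
\end{proof}

\section{Congruence coverings and sparse families of walls}

The main result of this section is (\ref{sparse}). We first label the hyperplanes by integer vectors.

\begin{lemma}\label{labels}
There are a representation $\tau:G\to GL(N,{\mathbb Z})$ and an injective, $\tau$-equivariant map $\lambda$ from the set of hyperplanes of $X$ to ${\mathbb Z}^N$.
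\end{lemma}

\begin{proof}
Let $A\supset G$ be the right-angled Artin group. The complex $X$ is a $G$-invariant convex subcomplex of the universal cover of the Salvetti complex, so distinct hyperplanes of $X$ extend to distinct hyperplanes there. Those hyperplanes correspond to pairs $(s,gA_s)$. Here $s$ is a standard generator, $g\in A$, and $A_s$ is generated by the other standard generators that commute with $s$.

Let $r_s:A\to A_s$ be the retraction that kills the remaining generators. Let $\rho$ be a faithful representation of $A$ by integer matrices \cite{DJ}. The element $g\,r_s(g)^{-1}$ lies in the coset $gA_s$ and depends only on this coset. So $gA_s\mapsto\rho(g\,r_s(g)^{-1})$ is injective. It is equivariant for the linear action
$$h\cdot T=\rho(h)\,T\,\rho(r_s(h))^{-1}$$
of $A$ on integer matrices, and its values are non-zero. Take the direct sum of these actions over $s$.
\end{proof}

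The {\em residue} of a hyperplane $W$ modulo $3^a$ is the image of $\lambda(W)$ in $({\mathbb Z}/3^a)^N$. The subgroup $G_a=\ker\bigl(G\to GL(N,{\mathbb Z}/3^a)\bigr)$ preserves residues and has index at most $3^{aN^2}$.

\begin{lemma}\label{residues}
There is $c>0$ with the following property. If $W$ crosses a flat $Z$ and the orbit $P_ZW$ is infinite, then for every $a\ge1$ this orbit has at least $c\,3^a$ distinct residues modulo $3^a$.
\end{lemma}

\begin{proof}
The number of residues is constant on each of the finitely many $G$-orbits of pairs $(W,Z)$, so it suffices to treat one pair. Since $P_Z$ is finitely generated and abelian, some $g\in P_Z$ has no non-trivial power fixing $W$. After replacing $g$ by a power, $\tau(g)=I+3T$ for an integer matrix $T$. Put $v=\lambda(W)$. Then $Tv\ne0$; let $3^e$ be the largest power of $3$ dividing it. For $j\ge1$
$$\tau(g)^jv-v=3j\Bigl(I+\sum_{i=2}^j\binom{j-1}{i-1}\frac{3^{i-1}}{i}\,T^{i-1}\Bigr)Tv.$$
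For $i\ge2$ the number $3^{i-1}/i$ is divisible by $3$ in the $3$-adic integers. So the matrix in parentheses is invertible over that ring. Hence $\tau(g)^jv\equiv v$ modulo $3^a$ implies $j\ge3^{a-1-e}$.
\end{proof}

The next lemma is the essential use of the hypothesis that cusps are abelian.

\begin{lemma}\label{abelian}
Suppose $Z$ is a flat and $1\ne g\in P_Z$. There is a hyperplane $W$ crossing $Z$ such that $P_ZW$ is infinite, and every member of $P_ZW$ crosses every $\langle g\rangle$-orbit in $X$.
\end{lemma}

\begin{proof}
In this proof we use the CAT(0) metric on the cube complex. The element $g$ has an axis in the subcomplex spanned by $Z$. Two distant points of the axis lie strictly on opposite sides of some hyperplane $W$ crossing $Z$. Distance to $W$ is a convex function, so the two ends of the axis move infinitely far from $W$, on opposite sides. Every $\langle g\rangle$-orbit stays a bounded distance from the axis and so does the same. Thus $W$ crosses every orbit, and no non-trivial power of $g$ fixes $W$. Each $h\in P_Z$ commutes with $g$, hence permutes the $\langle g\rangle$-orbits, so $hW$ also crosses them all.
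\end{proof}

We say that a hyperplane {\em meets} a ball of $X$ if its carrier does.

\begin{theorem}[sparse wall theorem]\label{sparse}
Suppose $o\in X$ and $\Wcal_0$ is a finite set of hyperplanes. Set $m=2N^2+|\Wcal_0|$. For every $R>0$ there are a subgroup $G'\subset G$ of finite index and a $G'$-invariant set of hyperplanes $\Wcal\supset\Wcal_0$ such that
\begin{enumerate}
\item[(W1)] each ball of radius $R$ in $X$ meets at most $m$ members of $\Wcal$;
\item[(W2)] no member of $\Wcal\setminus\Wcal_0$ meets the ball of radius $R$ about $o$;
\item[(W3)] if $Z$ is a flat and $1\ne g\in P_Z$, then each $\langle g\rangle$-orbit in $X$ is crossed by a member of $\Wcal$.
\end{enumerate}
\end{theorem}

\begin{proof}
Increase $R$ so that every member of $\Wcal_0$ meets the $R$-ball about $o$. There are finitely many $G$-orbits of pairs of distinct hyperplanes that meet a common $R$-ball. Since $\lambda$ is injective and equivariant, for all large $a$ the members of every such pair have different residues modulo $3^a$.

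Mark each element of $({\mathbb Z}/3^a)^N$ independently with probability $3^{-a/2}$. Let $\Wcal$ be the set of hyperplanes whose residue is marked or equals the residue of a member of $\Wcal_0$. This set is invariant under $G'=G_a$. We show that each condition fails with probability tending to $0$ as $a\to\infty$. Implied constants may depend on $R$ but not on $a$.

A given $R$-ball meets $O(1)$ hyperplanes, and their residues are distinct. The probability that at least $2N^2+1$ of them are marked is $O(3^{-aN^2-a/2})$. There are $O(3^{aN^2})$ orbits of balls under $G_a$. At most $|\Wcal_0|$ unmarked members of $\Wcal$ meet any one ball. So (W1) fails with probability $O(3^{-a/2})$.

Condition (W2) can fail only if a marked hyperplane meets the ball about $o$. This also has probability $O(3^{-a/2})$.

By (\ref{abelian}), condition (W3) holds if $\Wcal$ contains a member of $P_ZW$ for every pair $(W,Z)$ as in (\ref{residues}). For one pair the probability of failure is at most
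$$(1-3^{-a/2})^{c\,3^a}\le\exp(-c\,3^{a/2}).$$
There are $O(3^{aN^2})$ orbits of pairs under $G_a$, so the total tends to $0$.
\end{proof}

\section{The faces of a chamber}\label{faces}

Throughout this section we fix $o\in X$, a finite set $\Wcal_0$ of hyperplanes and a number $\sigma\ge1$. These determine $m\ge2$ by (\ref{sparse}). With $\kappa$ from (\ref{extend}) they determine $L$ by (\ref{chain}). {\bf The constant $L$ does not depend on $R$.} Choose any $R\ge4L\,2^{4L}$, and let $G'$ and $\Wcal$ be given by (\ref{sparse}).

\begin{definition}
The {\em chamber} $C$ is the set of vertices of $X$ that are not separated from $o$ by any member of $\Wcal$. A hyperplane $W\in\Wcal$ {\em bounds} $C$ if its {\em face} $F_W=C\cap N(W)$ is non-empty. Two bounding hyperplanes are {\em linked} if $d(\widehat F_W,\widehat F_{W'})\le\sigma$. A {\em cluster} is a connected component of the graph defined by this relation.
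\end{definition}

The chamber and its faces are convex. Two bounding hyperplanes whose faces meet a common flat are linked, since two vertical rays in a horoball come within distance $1$. For a set $\Dcal$ of bounding hyperplanes put $F_\Dcal=\bigcup_{W\in\Dcal}F_W$.

Let $H$ be the stabilizer of $C$ in $G'$. The family $\Wcal$ partitions $X$ into sets permuted by $G'$, one of which is $C$. So an element of $G'$ that carries one vertex of $C$ into $C$ belongs to $H$. Thus $H$ has finitely many orbits on $C$.

\begin{lemma}\label{chamber}
There is $b$ such that $|C\cap Z|\le b$ for every flat $Z$. Hence $C$ is quasi-convex in $\hX$.
\end{lemma}

\begin{proof}
Let $b$ be the number of $G'$-orbits of pairs $(v,Z)$ with $v\in Z$. If $|C\cap Z|>b$, then some $1\ne g\in G'\cap P_Z$ carries a vertex of $C$ into $C$. So $g\in H$, and $C$ contains a $\langle g\rangle$-orbit. This contradicts (W3). The set $C\cap Z$ is convex, so its diameter is at most $b$, and (\ref{extend}) applies.
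\end{proof}

\begin{lemma}\label{clusterconvex}
If $\Dcal$ is a set of bounding hyperplanes that is connected under linking, then $\widehat F_\Dcal$ is $L$-quasi-convex.
\end{lemma}

\begin{proof}
Given two members of $\Dcal$, join them by a shortest chain $W_1,\dots,W_k$ in $\Dcal$ with consecutive terms linked. We apply (\ref{chain}) to the sets $\widehat F_{W_i}$. Only (C3) needs proof.

Suppose a closed $2L$-ball contains no vertex of height $0$. Then it lies in the horoball on one flat $Z$. The $W_i$ whose faces meet $Z$ are pairwise linked. Since the chain is shortest there are at most two of them.

Otherwise the ball contains a vertex $v\in X$, and lies within distance $4L$ of $v$. By (\ref{feet}) the feet of its vertices lie in the $R$-ball of $X$ about $v$. Now (W1) applies.
\end{proof}

\begin{proposition}\label{stabilizer}
The stabilizer $K\subset H$ of a cluster $\Ccal$ has finitely many orbits on $F_\Ccal$, and is convex cocompact. Its limit set is $\Lambda(F_\Ccal)$.
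\end{proposition}

\begin{proof}
There are finitely many $H$-orbits of pairs $(v,W)$ with $v\in F_W$. The group $H$ permutes the clusters. So if two pairs with hyperplanes in $\Ccal$ are in one $H$-orbit, they are in one $K$-orbit. It remains to show that $F_\Ccal$ is quasi-convex.

By (\ref{chamber}), geodesics with endpoints in $F_\Ccal$ have bounded height. By (\ref{clusterconvex}), each of their points is within $L$ of a vertex of $\widehat F_\Ccal$. That vertex also has bounded height, so it is a bounded distance from its foot, which is in $F_\Ccal$.
\end{proof}

Next we divide the complement of the chamber among the clusters.

\begin{lemma}\label{color}
There is an $H$-equivariant function $\chi$ from the vertices of $\hX$ outside $C$ to the set of clusters, with these properties.
\begin{enumerate}
\item[(K1)] Adjacent vertices outside $C$ have the same value.
\item[(K2)] If a bounding hyperplane $W$ separates $v\in X$ from $C$, then $W\in\chi(v)$ and $\pi_C(v)\in F_W$. Every $v\in X\setminus C$ has such a $W$.
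\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $v\in X\setminus C$. A geodesic from $o$ to $v$ leaves $C$ across a bounding hyperplane that separates $v$ from $C$. Let $W$ be any such hyperplane, and put $u=\pi_C(v)$.

If $u\notin N(W)$, then some hyperplane $W'$ separates $u$ from $N(W)$. Since $N(W)$ meets $C$, the hyperplane $W'$ crosses $C$. By (G2) a geodesic from $v$ to $u$ stays on one side of $W'$. But it crosses $W$ and so meets $N(W)$, a contradiction. Thus $u\in F_W$. All choices of $W$ are therefore linked, and we define $\chi(v)$ to be their cluster.

Suppose $v,v'\in X\setminus C$ are adjacent, and are separated from $C$ by bounding hyperplanes $W$ and $W'$. If neither hyperplane separates both vertices from $C$, then both are dual to the edge $vv'$, so $W=W'$, which is absurd. Hence $\chi(v)=\chi(v')$.

Let $Z$ be a flat. By (\ref{chamber}) the set $Z\setminus C$ is non-empty. We claim $\chi$ is constant on it. If $Z$ misses $C$, this holds because $Z$ is connected. Otherwise $\pi_C(Z)\subset Z$ by (G1), so all the faces involved meet $Z$ and their hyperplanes are linked. Give this constant value to every vertex of positive height in the horoball on $Z$.
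\end{proof}

If two sequences in $\bX$ converge to $\xi\in\partial G$, then geodesics joining corresponding terms converge uniformly to $\xi$. So when $\xi\notin\Lambda(C)$, property (K1) shows that $\chi$ is constant on the vertices in some neighborhood of $\xi$. This extends $\chi$ to a locally constant function on $\partial G\setminus\Lambda(C)$. For a cluster $\Ccal$ define the open set
$$U_\Ccal=\{\xi\in\partial G\setminus\Lambda(C):\chi(\xi)=\Ccal\}.$$

\begin{lemma}\label{exit}
Suppose $\gamma$ is a geodesic from a vertex of $C$ to a point $p$ with $\chi(p)=\Ccal$, where $p$ is a vertex or a point of $\partial G$. Then $\gamma$ passes within distance $b$ of $F_\Ccal$. If $p\in\partial G$, then $\gamma$ also passes within distance $1$ of $\widehat F_\Ccal$.
\end{lemma}

\begin{proof}
There is a last vertex $x$ of $\gamma$ in $C$, and $\chi=\Ccal$ at all later vertices. If the next vertex has height $0$, then $x\in F_\Ccal$ by (K2), and both assertions follow.

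Otherwise $\gamma$ enters the horoball on a flat $Z$ containing $x$, and $\chi=\Ccal$ on $Z\setminus C$. By (G1) and (K2),
$$\pi_C(v')\in Z\cap F_\Ccal\qquad\text{for all }v'\in Z\setminus C.$$
Since $C\cap Z$ has diameter at most $b$, the first assertion follows.

Now suppose $p\in\partial G$. If $\gamma$ stays in $\widehat C$ after $x$, then it stays in this horoball and its height is unbounded. At a height $k$ with $2^k\ge b$ it is within distance $1$ of $\widehat F_\Ccal$. If not, then it first leaves $\widehat C$ along a horizontal edge of this horoball, from $(v,k)$ to $(v',k)$ with $v\in C$ and $v'\notin C$. By (G1) the vertex $u=\pi_C(v')$ satisfies $d_X(u,v)\le2^k$. So $(v,k)$ is within distance $1$ of $(u,k)\in\widehat F_\Ccal$.
\end{proof}

\begin{proposition}\label{wall}
Suppose $\Ccal$ is a cluster with stabilizer $K$. Then $\partial G\setminus\Lambda(K)$ is the disjoint union of the $K$-invariant open sets $U_\Ccal$ and $U'=\partial G\setminus(U_\Ccal\cup\Lambda(K))$. If both are non-empty, then $K$ is a codimension-$1$ subgroup of $G$.
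\end{proposition}

\begin{proof}
The set $U_\Ccal$ is open and $K$-invariant, and it misses $\Lambda(K)\subset\Lambda(C)$. Suppose points $p_j$ with $\chi(p_j)=\Ccal$ converge to $\xi\in\partial G$. If $\xi\notin\Lambda(C)$, then $\xi\in U_\Ccal$. Otherwise choose $x_j\in C$ converging to $\xi$. Geodesics from $x_j$ to $p_j$ converge to $\xi$, and by (\ref{exit}) they pass within $b$ of $F_\Ccal$. So $\xi\in\Lambda(K)$. In particular $U_\Ccal\cup\Lambda(K)$ is closed, and $U'$ is open.

The set $Y=\{v\in X\setminus C:\chi(v)=\Ccal\}$ is $K$-invariant. By (\ref{color}) every edge of $X$ leaving $Y$ ends in $F_\Ccal$, so there are finitely many $K$-orbits of such edges. Every point of $\partial G$ is a limit of vertices of $X$. We have seen that those near a point of $U_\Ccal$ are in $Y$, and those near a point of $U'$ are not. Such points are outside $\Lambda(K)$. So $Y$ and $X\setminus Y$ each contain infinitely many $K$-orbits, and $X/K$ has more than one end.
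\end{proof}

\section{Constructing convex cocompact walls}

It remains to place a cluster where we want it. Fix a metric $\varrho$ on the compact space $\bX$. For $S\subset\hX$, the {\em $\sigma$-shadow} of $S$ is the union of the closed $\sigma$-neighborhood of $S$ and the endpoints of the geodesic rays from $o$ that meet this neighborhood.

\begin{lemma}\label{shadow}
Given $L$, $\sigma$ and $\eta>0$, there is $r$ with the following property. If $A\subset X$ misses the $r$-ball of $X$ about $o$, and $\widehat A$ is $L$-quasi-convex, then the $\sigma$-shadow of $\widehat A$ has $\varrho$-diameter less than $\eta$.
\end{lemma}

\begin{proof}
By (\ref{feet}), $d(o,\widehat A)$ tends to infinity with $r$. The Gromov product at $o$ of two points of the shadow is at least $d(o,\widehat A)$ minus a constant depending only on $L$, $\sigma$ and $\delta$. By compactness, points with sufficiently large Gromov product are as $\varrho$-close as we wish.
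\end{proof}

\begin{proof}[Proof of (\ref{main})]
Let $E$ and $F$ be the closed sets, and choose $\eta>0$ with $2\eta<\varrho(E,F)$. For a hyperplane $W$, let $W^+$ be the half-space not containing $o$, and put $A_W=W^+\cup N(W)$. By (\ref{extend}) the set $\widehat A_W$ is a union of two intersecting $\kappa$-quasi-convex sets, so it is $(\kappa+\delta)$-quasi-convex. By (\ref{shadow}) there is $r$ such that the $1$-shadow of $\widehat A_W$ has diameter less than $\eta$ whenever $W$ does not meet the $r$-ball about $o$.

\medskip
{\bf Step 1: the choice of $\Wcal_0$.} Let $r'$ be an integer greater than the number of hyperplanes that meet the $r$-ball about $o$. Let $\Vcal$ be the finite set of hyperplanes that meet the $r'$-ball about $o$ but not the $r$-ball. The first $r'$ edges of a geodesic from $o$ are dual to distinct hyperplanes, so one of these is in $\Vcal$. Hence the sets $W^+$ with $W\in\Vcal$ cover all but finitely many vertices of $X$. Define
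$$\Wcal_0=\{W\in\Vcal:\Lambda(W^+)\cap E\ne\emptyset\},\qquad C_0=X\setminus\bigcup_{W\in\Wcal_0}W^+.$$
All but finitely many vertices of $C_0$ lie in the half-spaces $W^+$ with $W\in\Vcal\setminus\Wcal_0$. Therefore $\Lambda(C_0)\cap E=\emptyset$. For $W\in\Wcal_0$ the $1$-shadow of $\widehat A_W$ lies within $\eta$ of $E$.

Set $\sigma=2r'$. This fixes $m$ and $L$ as in section (\ref{faces}). Now choose $R\ge\max(r',4L\,2^{4L})$ large enough to serve as the radius in (\ref{shadow}) for $L$, $\sigma$ and $\eta$. We obtain $\Wcal$ and a chamber $C\subset C_0$.

\medskip
{\bf Step 2: there is a cluster $\Ccal$ with $E\subset U_\Ccal$.} Let $\Wcal_1$ be the set of $W\in\Wcal_0$ whose carrier meets $C_0$. For such $W$ put $u=\pi_{N(W)}(o)$. Then $d_X(o,u)\le r'$, and $u\in C_0$ by (G1). By (W2) no member of $\Wcal\setminus\Wcal_0$ separates $u$ from $o$, so $u\in C$. Thus every member of $\Wcal_1$ bounds $C$, and any two are linked. They lie in a single cluster $\Ccal$.

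A geodesic from $o$ to a vertex $v\in X\setminus C_0$ leaves $C_0$ across a member of $\Wcal_1$. So $\chi(v)=\Ccal$ by (K2). Each point of $E$ is a limit of such vertices and lies outside $\Lambda(C)$. Hence $\Wcal_1$ is non-empty and $E\subset U_\Ccal$.

\medskip
{\bf Step 3: the cluster stays near $E$.} Let $\Dcal$ be a connected component, under linking, of $\Ccal\setminus\Wcal_0$. By (\ref{clusterconvex}) the set $\widehat F_\Dcal$ is $L$-quasi-convex. By (W2) the set $F_\Dcal$ misses the $R$-ball about $o$. So the $\sigma$-shadow of $\widehat F_\Dcal$ has diameter less than $\eta$. Since $\Ccal$ is connected, a member of $\Dcal$ is linked to some $W\in\Ccal\cap\Wcal_0$. This shadow therefore contains a point of $\widehat F_W\subset\widehat A_W$, and so it lies within $2\eta$ of $E$.

It follows that the $1$-shadow of $\widehat F_\Ccal$ lies within $2\eta$ of $E$. It contains $F_\Ccal$, and by (\ref{exit}) it contains $U_\Ccal$. Let $K$ be the stabilizer of $\Ccal$. By (\ref{stabilizer}) it is convex cocompact, and $U_\Ccal\cup\Lambda(K)$ misses $F$. By (\ref{wall}) it separates $E$ from $F$.
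\end{proof}

\begin{proof}[Proof of (\ref{manifolds})]
The group $\Gamma$ is hyperbolic relative to its cusp subgroups, which are virtually abelian, and its Bowditch boundary is $\partial{\mathbb H}^n$ \cite{Bo2}. Let $K$ be given by (\ref{main}). All limit points of $K$ are conical. This is a property of the action on the boundary, so $K$ is convex cocompact as a Kleinian group \cite{Bo1}.

Write its domain of discontinuity as $U\sqcup U'$, where $U\supset E$ and $U'\supset F$ are open and invariant. Then $({\mathbb H}^n\cup U\cup U')/K$ is a compact manifold with boundary $(U/K)\sqcup(U'/K)$. The inner boundary of a collar of $U/K$ is the required hypersurface.
\end{proof}

\begin{corollary}\label{dimension}
Suppose $G$ is as in (\ref{main}) and $\dim\partial G\ge k\ge1$. Then $G$ has a torsion-free convex cocompact subgroup of cohomological dimension at least $k$. If $k\ge2$, then $G$ has a one-ended convex cocompact subgroup. In (\ref{manifolds}) there is a convex cocompact subgroup with the same cohomological dimension, $n-1$, as $\Gamma$.
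\end{corollary}

\begin{proof}
For compact metric spaces, covering dimension equals small inductive dimension. So there are a point $\xi$ and a non-empty closed set $F\not\ni\xi$ such that every open neighborhood of $\xi$ whose closure misses $F$ has frontier of dimension at least $k-1$. If $K$ separates $\xi$ from $F$, then $\Lambda(K)$ contains such a frontier. The group $K$ given by (\ref{main}) is word-hyperbolic with boundary $\Lambda(K)$. By Bestvina and Mess \cite{BM} its cohomological dimension is $\dim\Lambda(K)+1\ge k$.

If $k\ge2$, then $K$ is not free. By the theorems of Stallings and Grushko it has a one-ended free factor, and a free factor is quasi-convex in $K$.
\end{proof}

An action on a CAT(0) cube complex is {\em relatively geometric} \cite{EG} if it is cocompact, each peripheral subgroup fixes a point, and each cell stabilizer is finite or has finite index in a conjugate of a peripheral subgroup.

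\begin{corollary}\label{relative}
Suppose $G$ is as in (\ref{main}), $\partial G$ is connected and is not a point, and the peripheral subgroups have rank at least $2$. Then $G$ acts relatively geometrically on a CAT(0) cube complex with convex cocompact hyperplane stabilizers and finite edge stabilizers.
\end{corollary}

\begin{proof}
We use the boundary criterion of Einstein and Groves \cite[Theorem 2.6]{EG}, for one-ended peripheral subgroups. Its input is a family of full, relatively quasi-convex, codimension-$1$ subgroups with this property: any two points of $\partial G$ lie in components of $\partial G\setminus\Lambda(K)$ that are in different $K$-orbits, for some $K$ in the family. Its conclusion is that the action on the cube complex dual to finitely many of these subgroups is relatively geometric.

A convex cocompact subgroup is full, so (\ref{wall}) and the proof of (\ref{main}) supply such a family. Hyperplane stabilizers are commensurable with conjugates of its members. An infinite edge stabilizer would be an infinite parabolic subgroup of a hyperplane stabilizer, and there are none.
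\end{proof}

\section{Boundary of higher genus}\label{genus}

The fundamental group of a compact hyperbolic $3$-manifold with totally geodesic boundary is virtually compact special \cite{Wise}, and is hyperbolic relative to the boundary subgroups. Here the analogue of the theorem of Masters and Zhang is false. The following is an elementary variant of a phenomenon found by Manning and Ruffoni \cite{MR} using property (T). The count is in the spirit of \.Zuk's criterion \cite{Zuk}.

\begin{proposition}
There is a compact hyperbolic $3$-manifold $M$ with totally geodesic boundary such that every closed, orientable, $\pi_1$-injective immersed surface of genus at least $2$ in $M$ contains an essential loop homotopic into $\partial M$.
\end{proposition}

\begin{proof}
Take the regular truncated tetrahedron with dihedral angle $\pi/6$ between its hexagonal faces. Repeated reflection in these faces tiles a convex set $\tilde M\subset{\mathbb H}^3$ bounded by disjoint planes. Let $M$ be the quotient by a torsion-free, orientation-preserving subgroup of finite index in the reflection group. Call an edge of the tiling {\em long} if it joins two boundary planes. It is perpendicular to both, and lies in $12$ hexagons.

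Suppose a surface as in the statement has group $K$, and no non-trivial element of $K$ preserves a boundary plane. By a theorem of Thurston, see \cite{Ca}, the group $K$ is convex cocompact. So it is quasi-Fuchsian and its limit set is a Jordan curve $J$. Each boundary plane faces an open disc at infinity that is disjoint from $J$. Color the plane according to the side of $J$ containing this disc. The discs have dense union, so both colors occur. Hence some long edge is {\em mixed}: it joins planes of different colors.

The line through a mixed edge has its endpoints on opposite sides of $J$, so it meets the convex hull of $J$. This hull lies in $\tilde M$, so the edge itself meets the hull. Thus the number $e\ge1$ of $K$-orbits of mixed edges is finite. A hexagon with a mixed edge has exactly two. Since $K$ acts freely on edges and hexagons, there are $12e/2=6e$ orbits of such hexagons.

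In each of these hexagons a unique short side joins the two mixed edges. These sides form a simple planar graph in each boundary plane, whose vertices are the ends of mixed edges. Since $K$ acts freely on the set of planes, each graph is finite. Over a set of orbit representatives of planes, the graphs have $2e$ vertices and $6e$ edges in total. But a finite simple planar graph with $j\ge1$ vertices has fewer than $3j$ edges.
\end{proof}

\section{Comparison with the proof of Baker and Cooper}\label{compare}

The starting point of this paper is the construction in \cite{BC2}, which in turn follows \cite{MZ1} and \cite{MZ2}. There, two families of cusped surfaces cut each cusp torus into a disc, and the closed surface appears on the boundary of their union with the cusps. Condition (W3) and the clusters of faces play the same roles here.

The difference lies in how convexity is obtained. Baker and Cooper arrange that exactly two rank-$1$ cusps enter each rank-$2$ cusp, by means of a theorem about coverings of surfaces. They then apply the convex combination theorem of \cite{BC1}, a relative of Gitik's theorem \cite{Gi}, one piece at a time. The thickening this requires grows with the number of pieces, and unintended intersections must be excluded. In (\ref{chain}) all intersections are allowed, and the constant depends only on local multiplicity. Theorem (\ref{sparse}) bounds that multiplicity independently of scale, because the degree of a congruence covering is polynomial in the number of residues available in each cusp. So no combinatorics need be arranged, and the dimension plays no part.

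The use of congruence subgroups to separate hypersurfaces goes back to Millson \cite{Mi}; see also \cite{BHW}. Choosing a linear representation in which a given subgroup is algebraically defined, as in (\ref{labels}), is an idea used by Louder, McReynolds and Patel \cite{LMP}.

In dimension $3$ our argument takes Wise's theorem as input, so it does not replace the proofs cited above. Nor does it give the nearly Fuchsian surfaces of \cite{KW}. The surface subgroups of cusped arithmetic manifolds constructed in \cite{EZ} have codimension greater than one when $n\ge4$. It would be interesting to know whether the hypersurfaces in (\ref{manifolds}) can be chosen with small principal curvatures.

\small
\begin{thebibliography}{99}

\bibitem{BC1} M. Baker and D. Cooper, {\em A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).

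\bibitem{BC2} M. Baker and D. Cooper, {\em Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. 15 (2015).

\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, {\em Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).

\bibitem{BM} M. Bestvina and G. Mess, {\em The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem{Bo1} B. Bowditch, {\em Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).

\bibitem{Bo2} B. Bowditch, {\em Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem{Ca} R. Canary, {\em A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).

\bibitem{CF} D. Cooper and D. Futer, {\em Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. 23 (2019).

\bibitem{CLR} D. Cooper, D. Long and A. Reid, {\em Essential closed surfaces in bounded 3-manifolds}, J. Amer. Math. Soc. 10 (1997).

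\bibitem{DJ} M. Davis and T. Januszkiewicz, {\em Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra 153 (2000).

\bibitem{DS} C. Dru\c{t}u and M. Sapir, {\em Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem{DT} G. Duchamp and J.-Y. Thibon, {\em Simple orderings for free partially commutative groups}, Internat. J. Algebra Comput. 2 (1992).

\bibitem{EZ} S. Edelman-Mu\~noz and M. Zshornack, {\em Thin surface subgroups of non-uniform arithmetic lattices in ${\rm SO}^+(n,1)$}, arXiv:2605.11129.

\bibitem{EG} E. Einstein and D. Groves, {\em Relative cubulations and groups with a 2-sphere boundary}, Compos. Math. 156 (2020).

\bibitem{Gi} R. Gitik, {\em Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

\bibitem{GM} D. Groves and J. Manning, {\em Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

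\bibitem{HW} F. Haglund and D. Wise, {\em Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{Hr} G. C. Hruska, {\em Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem{KW} J. Kahn and A. Wright, {\em Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. 170 (2021).

\bibitem{LMP} L. Louder, D. B. McReynolds and P. Patel, {\em Zariski closures and subgroup separability}, Selecta Math. 23 (2017).

\bibitem{MR} J. Manning and L. Ruffoni, {\em Incubulable hyperbolic 3-pseudomanifold groups}, arXiv:2601.02655.

\bibitem{MZ1} J. Masters and X. Zhang, {\em Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. 12 (2008).

\bibitem{MZ2} J. Masters and X. Zhang, {\em Quasi-Fuchsian surfaces in hyperbolic link complements}, arXiv:0909.4501.

\bibitem{Mi} J. Millson, {\em On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

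\bibitem{SW} M. Sageev and D. Wise, {\em Cores for quasiconvex actions}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{Si} A. Sisto, {\em Projections and relative hyperbolicity}, Enseign. Math. 59 (2013).

\bibitem{Wise} D. Wise, {\em The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton University Press, 2021.

\bibitem{Zuk} A. \.Zuk, {\em Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
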